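# The $u$-invariant of function fields in two variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Becher, Daans and Mehmeti determined the optimal bound for the $u$-invariant of function fields in one variable over a nondyadic henselian valued field in terms of the value group and the residue field. We prove the same formula for function fields in two variables. It follows that the function field of a surface over any real closed field has $u$-invariant $4$. The proof rests on a new local-global principle for surfaces. This principle also applies in residue characteristic $2$, where it gives a sharp bound over defectless fields of characteristic $0$.

Classification (MSC 2020): 11E04, 11E81, 12D15, 12J10, 14G22

## 1. Introduction

Following Elman and Lam [EL73], the *$u$-invariant* $u(F)$ of a field $F$ is the supremum of the dimensions of anisotropic torsion quadratic forms over $F$. Over a nonreal field, including any field of characteristic $2$, every anisotropic form counts as torsion. For a field $K$ and $n\in\mathbb N$ we set
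$$u_n(K)=\sup\{u(F)\mid F/K\text{ finitely generated of transcendence degree }n\},$$
and we call such extensions *function fields in $n$ variables*.

Let $(K,v)$ be a henselian valued field with value group $vK$ and residue field $Kv$, where $\mathrm{char}(Kv)\neq2$. The main theorem of Becher, Daans and Mehmeti [BDM, Theorem 6.2] states that
$$u_1(K)=[vK:2vK]\cdot u_1(Kv).\tag{1}$$
For complete discrete valuations this is due to Harbater, Hartmann and Krashen [HHK09] and to Scheiderer [Sch09].

In more than one variable, the exact bounds known to us come from counting arguments for systems of forms. This is the case for Tsen–Lang theory and for Leep's theorem over $p$-adic fields [Lee13]. Such arguments need information on $Kv$ that goes beyond $u$-invariants. Our main result requires no such information.

**Theorem 1** (Theorem 6.2). *Let $(K,v)$ be a henselian valued field with $\mathrm{char}(Kv)\ne2$. Then*
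$$u_2(K)=[vK:2vK]\cdot u_2(Kv).$$
*If all function fields in two variables over $Kv$ have the same $u$-invariant $u$, then all function fields in two variables over $K$ have $u$-invariant $[vK:2vK]\cdot u$.*

Pfister conjectured that $u_n(R)\le2^n$ for every real closed field $R$. Benoist [Ben19] proved this for $n=2$ and archimedean $R$, and he points out that his Hodge-theoretic method does not reach other real closed fields. Theorem 1 removes the archimedean hypothesis (Corollary 6.3). Forms over nonreal function fields are also the subject of the recent preprint [Bera26], and we claim no priority for the nonreal case of that corollary.

Formula (1) comes from a local-global principle for curves [CTPS12, Meh19, BDGMZ]. For surfaces, Mehmeti [Meh22] proved such a principle near fibres of a fibration into curves. The literal global analogue is false in all dimensions at least $4$ (Example 5.2); see [AS] for a related failure over algebraically closed fields. We show in Theorem 5.1 that it becomes true in dimensions at least $6$ if the residue forms along curves are required to have Witt index at least $2$. That extra condition is automatic in the application to the $u$-invariant.

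Theorem 5.1 has no hypothesis on the residue characteristic, which leads to our second result. We write $k^{(2)}$ for the subfield of squares of a field $k$ of characteristic $2$.

**Theorem 2** (Theorem 7.3). *Let $(K,v)$ be a defectless henselian valued field with $\mathrm{char}(K)=0$ and $\mathrm{char}(Kv)=2$. Set $\delta=[vK:2vK]\cdot[Kv:Kv^{(2)}]$. Then*
$$2^n\delta\le u_n(K)\le2^{n+1}\delta\qquad\text{for }n\in\{1,2\}.$$

The upper bound is attained (Corollary 7.4). The case $n=1$ is a step towards the case $n=2$. For complete discrete valuations it is the inequality conjectured by Parimala and Suresh [PS14], who proved it for perfect $Kv$ and obtained finiteness in [PS15].

To prove Theorem 5.1 we view the surface as a curve $C$ over the function field $E$ of another curve, and we look for an $E$-point on a variety of isotropic sections over $C$. Passing to a parameter space over $E$ is an idea familiar from de Jong–He–Starr [dJHS11] and Lieblich [Lie15]. Spaces of sections of quadric surface fibrations were studied by Hassett and Tschinkel [HT12]. Section 3 gives a patching statement for varieties with enough rational parametrisations, and Section 4 constructs such parametrisations. The reduction to rank $1$ in Section 6 follows [BDM].

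One would like (1) to hold for every $u_n$, and for defectless fields in every residue characteristic. We do not prove this for $n\ge3$, and in residue characteristic $2$ our bounds differ by a factor of $2$ in general.

## 2. The $u$-invariant in bounded transcendence degree

For a valuation $w$ on a field $L$, we denote by $\mathcal O_w$ its valuation ring and, in rank $1$, by $L^w$ the completion. We write $\mathrm{rrk}$ for the rational rank. We use the following facts.

- **(F1)** If $w$ is henselian and $\mathrm{char}(Lw)\ne2$, then $u(L)=[wL:2wL]\,u(Lw)$, and a $w$-unimodular form is torsion if and only if its residue form is torsion [BDM, Prop. 4.6, Theorem 3.11].
- **(F2)** For any $w$, one has $u(L)\ge[wL:2wL]\,u(Lw)$ if $L$ is nonreal or $u(Lw)$ is even [BDM, Prop. 4.4].
- **(F3)** If $H\subseteq G$ are torsion-free abelian groups and $r=\mathrm{rrk}(G/H)<\infty$, then $[G:2G]\le2^r[H:2H]$, with equality if $G/H$ is finitely generated [BDM, Prop. 2.1].
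- **(F4)** The $u$-invariant of a real field is even or infinite, and no field of characteristic different from $2$ has $u$-invariant $5$ [Lam05, Chap. XI, §6].

We also need the local-global principle for curves. It is due to Mehmeti [Meh19] for complete fields and was extended in [BDGMZ, Section 4].

**Theorem 2.1.** *Let $(L,w)$ be henselian of rank $1$ with $\mathrm{char}(L)\ne2$, and let $F/L$ be a function field in one variable. Every anisotropic form of dimension at least $3$ over $F$ stays anisotropic over $F^{w'}$ for some rank-$1$ valuation $w'$ on $F$ with $\mathcal O_w\subseteq\mathcal O_{w'}$.*

**Lemma 2.2.** *Let $K$ be a field and $v$ a valuation on $K$.*

(a) *We have $u_1(K)\ge2$ and $u_{i+1}(K)\ge2u_i(K)$. If $L/K$ has transcendence degree at most $i$, then $u_j(L)\le u_{i+j}(K)$.*

(b) *If $L/K$ is purely inseparable and $\mathrm{char}(K)\ne2$, then $u_n(L)=u_n(K)$.*

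(c) *For $n\ge1$ we have $u_n(K)\ge[vK:2vK]\,u_n(Kv)$.*

(d) *On every function field $F/K$ in $n$ variables there is an extension $w$ of $v$ such that $Fw/Kv$ is a function field in $n$ variables and $[wF:2wF]=[vK:2vK]$.*

(e) *If $K$ is perfect and $v$ is henselian of rank $1$, then $u_n(K)\le u_n(K^v)$.*

*Proof.* (a) The first two inequalities follow from [BDM, Props. 5.4 and 5.1]. For the third, note that a torsion form is defined and torsion over a finitely generated subextension.

(b) This follows from (a) and Springer's theorem on extensions of odd degree.

(c) For $n=1$ this is [BDM, Prop. 5.7]. In general, apply that case to the Gauss extension of $v$ to $K(X_1,\dots,X_{n-1})$.

(d) Extend a Gauss valuation from a rational subfield to $F$, and use (F3).

(e) The extension $K^v/K$ is separable. By [BDGMZ, Section 4], for any extension $F/K$ the ring $F\otimes_KK^v$ is therefore a domain, and $F$ is existentially closed in its fraction field. So anisotropic forms stay anisotropic. ∎

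## 3. Patching with rational parametrisations

In this section $(K,v)$ is complete of rank $1$ with countable value group. Let $S$ be a normal irreducible projective curve over $K$ with function field $E$ and Berkovich analytification $S^{\rm an}$. Let $\mathscr M$ be the sheaf of meromorphic functions. We recall three facts.

- Every $x\in S^{\rm an}$ determines a rank-$1$ valuation on $E$ whose ring contains $\mathcal O_v$. At a rigid point this is the order of vanishing. The henselisation $E_x$ of $E$ embeds over $E$ into $\mathscr M_x$ [Ber93, Theorems 2.1.5 and 2.3.3].
- Every open cover of $S^{\rm an}$ is refined by a *nice cover* [Meh19, Section 2]. This is a finite cover by connected affinoid domains $U_i$, none contained in another, whose pairwise intersections are finite sets of points of type $3$. We call these points *nodes*. Each node lies in exactly two of the $U_i$, and each $U_i$ contains a node. For a node $\eta$, the affinoid algebra of $\{\eta\}$ is the completion $H_\eta$ of $E$ at $\eta$.
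- Vector bundles can be glued along such a cover, they are algebraic, and the Čech complex computes their cohomology. These are the theorems of Tate and Kiehl together with GAGA [Ber90, Chapters 2–3], [Ber93, Section 1.3].

Fix a nice cover $(U_i)$. By weak approximation, $E$ is dense in $\prod_\eta H_\eta$. The next statement adapts the factorisation argument of [HHK09, Section 2] and [Meh19, Section 1] to a situation without a group action. See [Kra09] for a related extension.

**Proposition 3.1.** *Let $X$ be a smooth locally closed subvariety of pure dimension $d$ of an affine space over $E$. For each $i$, let $E_i$ be a field with $E\subseteq E_i\subseteq\mathscr M(U_i)$, let $Z_i$ be a smooth $E_i$-rational variety, and let $f_i:Z_i\to X_{E_i}$ be a smooth morphism. Assume that*
$$f_i(Z_i(H_\eta))\cap f_j(Z_j(H_\eta))\ne\emptyset\quad\text{for every node }\eta\in U_i\cap U_j.$$
*Then $X(E)\neq\emptyset$.*

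*Proof.* Over $H_\eta$, the variety $Z_i\times_XZ_j$ is smooth, has smooth projections and has a rational point. By the implicit function theorem, each of its dense open subsets has a rational point. We may therefore shrink the $Z_i$ and assume that $Z_i$ is open in $\mathbb A^{a_i}$.

Choose $p_{i,\eta}\in Z_i(H_\eta)$ with $f_i(p_{i,\eta})=f_j(p_{j,\eta})=:x_\eta$. Choose a linear map $\xi$ over $E$ from the ambient space to $\mathbb A^d$ which is étale on $X$ at all $x_\eta$. Choose matrices $A_i$ of size $a_i\times d$ over $K$ such that all the matrices
$$G_{i,\eta}=d(\xi f_i)_{p_{i,\eta}}\cdot A_i$$
are invertible. General choices of $\xi$ and $A_i$ have these properties.

Glue the trivial bundles of rank $d$ on the $U_i$ by the matrices $G_{j,\eta}^{-1}G_{i,\eta}$ to a bundle $\mathcal G$. Choose an effective divisor $P$ on $S$ with $H^1(\mathcal G(P))=0$. Let $\Gamma_i\subseteq\mathscr M(U_i)^d$ be the Banach space of sections of $\mathcal G(P)$ over $U_i$. Then the bounded linear map
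$$T:\prod_i\Gamma_i\to\prod_\eta H_\eta^d,\qquad T(\gamma)_\eta=G_{i,\eta}\gamma_i-G_{j,\eta}\gamma_j,$$
is surjective. By the open mapping theorem there is $\kappa>0$ such that every $h$ has a preimage of norm at most $\kappa\|h\|$.

For $p=(p_i)\in\prod_iE^{a_i}$ set
$$\Psi_p(\gamma)_\eta=\xi f_i(p_i+A_i\gamma_i)-\xi f_j(p_j+A_j\gamma_j).$$
Rational maps are strictly differentiable. Hence there is $\rho>0$ with the following property. Suppose that $|p_i-p_{i,\eta}|\le\rho$ for all $i$ and all nodes $\eta\in U_i$, and that $\|\gamma\|,\|\gamma'\|\le\rho$. Then the points $f_i(p_i+A_i\gamma_i)$ lie in a fixed neighbourhood of $x_\eta$ on which $\xi$ is injective, and
$$\|\Psi_p(\gamma)-\Psi_p(\gamma')-T(\gamma-\gamma')\|\le\tfrac1{2\kappa}\|\gamma-\gamma'\|.$$

By density we can choose such a $p$ with $\|\Psi_p(0)\|\le\rho/\kappa$. Start with $\gamma^{(0)}=0$. Obtain $\gamma^{(n+1)}$ from $\gamma^{(n)}$ by adding a $T$-preimage of $-\Psi_p(\gamma^{(n)})$ of norm at most $\kappa\|\Psi_p(\gamma^{(n)})\|$. Inductively, $\|\gamma^{(n)}\|\le\rho$ and $\|\Psi_p(\gamma^{(n)})\|\le2^{-n}\rho/\kappa$. So the sequence converges to some $\gamma$ with $\Psi_p(\gamma)=0$.

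The points $f_i(p_i+A_i\gamma_i)\in X(\mathscr M(U_i))$ now agree at all nodes. Their coordinates glue to meromorphic functions on $S^{\rm an}$, that is, to elements of $E$. ∎

## 4. Isotropic sections over a curve

Let $k$ be an infinite field with $\mathrm{char}(k)\ne2$, and let $C$ be a smooth projective geometrically connected curve over $k$. We write tensor products of bundles as products.

We fix a vector bundle $\mathcal E$ of rank $N\ge4$, a line bundle $\mathcal M$ and a quadratic map $q:\mathcal E\to\mathcal M$, with polar form $b(x,y)=q(x+y)-q(x)-q(y)$. We also fix a finite nonempty set $\Delta$ of closed points outside which $q$ is nondegenerate. The fibre at a point $c$ is denoted by $\mathcal E(c)$.

A *good line* is a line subbundle $\mathcal N\subseteq\mathcal E$ with $q|_{\mathcal N}=0$ such that the map $\mathcal E\to\mathcal M\mathcal N^{-1}$ induced by $b$ is surjective. Outside $\Delta$ the surjectivity is automatic. Two good lines $\mathcal N,\mathcal N'$ are *transverse* if $\mathcal N(c)\ne\mathcal N'(c)$ for all $c$ and $b(\mathcal N(c),\mathcal N'(c))\ne0$ for $c\in\Delta$. In that case $\mathcal E\to\mathcal M\mathcal N^{-1}\oplus\mathcal M\mathcal N'^{-1}$ is surjective.

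**Lemma 4.1.**

(a) *Assume that the generic fibre is isotropic and that, for each $c\in\Delta$, the fibre $\mathcal E(c)$ has an isotropic vector outside its radical. Then there are infinitely many good lines.*

(b) *Assume that $q$ has rank at least $4$ on every fibre. Given good lines $\mathcal N_1,\dots,\mathcal N_r$ with $r\ge1$, there is a good line transverse to all of them.*

*Proof.* (a) By Hensel's Lemma the given vectors lift to the completed local rings. The generic quadric is rational, so it satisfies weak approximation. Any isotropic line close enough to these lifts extends to a good line.

(b) By (a), there is a good line $\mathcal N_0$ different from the others. Let $z_j$ denote a local generator of $\mathcal N_j$. Choose a line bundle $\mathcal A$ such that $\mathcal E\mathcal A$ is globally generated. For $s\in H^0(\mathcal E\mathcal A)$, the vector
$$z=q(s)z_0-b(s,z_0)s$$
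is isotropic and is locally well defined up to a unit. We want, for $1\le j\le r$, that $z(c)\notin\mathcal N_j(c)$ for $c\notin\Delta$ and that $b(z,z_j)(c)\ne0$ for $c\in\Delta$. Then $z$ generates a good line as required. We examine these conditions at geometric points $c$.

Let $c\notin\Delta$ with $\mathcal N_0(c)\ne\mathcal N_j(c)$. The condition fails only if $s(c)\in\mathcal N_0(c)+\mathcal N_j(c)$, or if $q(s)$ and $b(s,z_0)$ both vanish at $c$. This has codimension at least $2$.

At the finitely many $c\notin\Delta$ with $\mathcal N_0(c)=\mathcal N_j(c)$, the condition fails only if $b(s,z_0)(c)=0$. This has codimension $1$.

For $c\in\Delta$, we have $b(z,z_j)=b(z_0,z_j)q(s)-b(s,z_0)b(s,z_j)$. This is a nonzero quadratic form in $s(c)$, because $q$ has rank at least $4$ and the two linear forms are nonzero.

Since $C$ has dimension $1$, a general $s$ satisfies all the conditions. ∎

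For a line bundle $\mathcal L$ on $C$, we view
$$V=H^0(\mathcal E\mathcal L),\qquad W=H^0(\mathcal M\mathcal L^2)$$
as affine spaces over $k$. We let $X\subseteq V$ be the zero scheme of $q:V\to W$. The differential of $q$ at $z$ is $b(z,\cdot)$.

A good line $\mathcal N$ gives a linear map $\pi:V\to B=H^0(\mathcal M\mathcal N^{-1}\mathcal L)$. Let $B^\circ\subseteq B$ be the open set of nonzero sections whose divisor is étale and disjoint from $\Delta$. We set
$$X_g=X\cap\pi^{-1}(g),\qquad X^\pi=X\cap\pi^{-1}(B^\circ).$$

**Proposition 4.2.** *Let $\mathcal N$ be a good line. If $\deg\mathcal L$ is large enough, then $B^\circ\ne\emptyset$, and the following hold for every field extension $k'/k$ and every $g\in B^\circ(k')$.*

(a) *The map $(q,\pi):V\to W\times B$ is smooth at some geometric point of $X_g$.*

(b) *If $N\ge5$, then $X_g$ is geometrically irreducible.*

(c) *If $N\ge5$, then $X_g$ is $k'$-rational in each of two cases: when $\mathcal E(c)$ has Witt index at least $2$ for every point $c$ of $\mathrm{div}(g)$, and when $X_g$ has a smooth $k'$-point.*

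*Proof.* Let $\mathcal E'=\mathcal N^\perp/\mathcal N$. We take $\deg\mathcal L$ so large that $\mathcal M\mathcal N^{-1}\mathcal L$ is very ample and $H^1(\mathcal N\mathcal L)=H^1(\mathcal E'\mathcal L)=0$. Then $\pi$ is surjective and $B^\circ\neq\emptyset$. Let $D=\mathrm{div}(g)$ and $m=\deg D$. We work over $k'$ and set
$$A=H^0(D,\mathcal E'\mathcal L),\qquad W_D=H^0(D,\mathcal M\mathcal L^2),\qquad H=H^1(\mathcal E'\mathcal N\mathcal M^{-1}).$$
The space $H$ does not depend on $\mathcal L$ or $g$. Let $h=\dim H$. Multiplication by $g$ gives exact sequences
$$0\to H^0(\mathcal N\mathcal L)\xrightarrow{\,g\,}W\to W_D\to0,\qquad H^0(\mathcal E'\mathcal L)\to A\xrightarrow{\,\lambda\,}H\to0.$$

For $z\in\pi^{-1}(g)$, the restriction $z|_D$ is orthogonal to $\mathcal N$, so it defines an element of $A$. This gives an affine-linear map from $\pi^{-1}(g)$ onto a fibre $\lambda^{-1}(h_0)$. For $n\in H^0(\mathcal N\mathcal L)$ we have $q(z+n)=q(z)+gn$. Hence the class of $z$ modulo $H^0(\mathcal N\mathcal L)$ contains a point of $X$ if and only if $q(z)|_D=0$, and this point is unique. It follows that $X_g$ is the product of an affine space with
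$$Y=\{y\in A\mid q(y)=0\text{ in }W_D,\ \lambda(y)=h_0\}.$$

Over an algebraic closure, $A=\bigoplus_{c\in D}A_c$ is a sum of $m$ nondegenerate quadratic spaces of dimension $N-2$. Let $P$ be the variety of tuples $(\ell_c)$ of isotropic lines $\ell_c\subseteq A_c$. Over $k'$ it is the Weil restriction along $D$ of the quadric of $\mathcal E'|_D$. Call a tuple *spanning* if $\lambda(\bigoplus_{c\ne c_0}\ell_c)=H$ for every $c_0\in D$.

By Serre duality, a nonzero linear form $\sigma$ on $H$ is a nonzero section of a fixed vector bundle on $C$, and $\sigma\lambda$ vanishes on $A_c$ if and only if this section vanishes at $c$. So there is a constant $\nu$, independent of $\mathcal L$ and $g$, such that $\sigma\lambda$ vanishes on at most $\nu$ of the $A_c$. We assume that $m>2(\nu+h)$.

(a) Each $A_c$ is spanned by its isotropic lines. Using any given set of $\nu+h$ points of $D$, we can therefore choose isotropic lines at distinct points, one at a time, until their images span $H$. Doing this for two disjoint sets of points produces a spanning tuple. For a spanning tuple there is $y\in\bigoplus\ell_c$ with $\lambda(y)=h_0$ and all $y_c\ne0$.

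Let $z\in X_g$ lie over such a $y$. We claim that $b(z,\ker\pi)=W$. This image contains $gH^0(\mathcal N\mathcal L)$, so it suffices to show that $b(y,\ker\lambda)=W_D$. Now $b(y,\cdot):A\to W_D$ is surjective, it vanishes on $\bigoplus\ell_c$, and $A=\ker\lambda+\bigoplus\ell_c$. This proves the claim. So $(q,\pi)$ is smooth at $z$.

(b) For $N\ge5$, the variety $P$ is geometrically irreducible of dimension $m(N-4)$. Fix $c_0$ and $\sigma\neq0$. The tuples with $\sigma\lambda(\ell_c)=0$ for all $c\ne c_0$ have codimension at least $m-1-\nu$. Letting $\sigma$ vary in a projective space of dimension $h-1$, we see that the non-spanning tuples have codimension at least $m-\nu-h>h$.

Consider the variety $\widetilde Y$ of pairs $((\ell_c),y)$ with $y\in\bigoplus\ell_c$ and $\lambda(y)=h_0$. It maps onto $Y$. Over the spanning tuples it is a bundle of affine spaces, irreducible of dimension $m(N-3)-h$. The rest of $\widetilde Y$ has smaller dimension. Since $Y$ is defined by $m+h$ equations in $A$, all its components have dimension at least $m(N-3)-h$. Hence $Y$ is geometrically irreducible.

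(c) The map $\widetilde Y\to Y$ is an isomorphism where all $y_c\ne0$. So $X_g$ is birational over $k'$ to the product of $P$ with an affine space. If $P(k')\ne\emptyset$, then $P$ is a product of Weil restrictions of isotropic quadrics, so it is rational. In the first case, $P(k')\neq\emptyset$ by Witt cancellation. In the second case, $P(k')\neq\emptyset$ by the Lang–Nishimura lemma, as $P$ is proper. ∎

**Proposition 4.3.** *Assume that $N\ge6$ and that $q$ has rank at least $4$ on every fibre. Let $\mathcal N,\mathcal N'$ be transverse good lines, with associated maps $\pi:V\to B$ and $\pi':V\to B'$. If $\deg\mathcal L$ is large enough, then $X^\pi$ and $X^{\pi'}$ are geometrically irreducible, and the open set*
$$X^{\pi,\pi'}=\{z\in X^\pi\cap X^{\pi'}\mid(q,\pi,\pi')\text{ is smooth at }z\}$$
*is nonempty.*

*Proof.* We may assume that $k$ is algebraically closed. By Proposition 4.2, the fibres of $X^\pi\to B^\circ$ are irreducible of dimension $\dim V-\dim W-\dim B$. Every component of $X$ has dimension at least $\dim V-\dim W$. So every component of $X^\pi$ dominates $B^\circ$, and there is only one. The same applies to $\pi'$.

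The subbundle $\mathcal K=\mathcal N^\perp\cap\mathcal N'^\perp$ has rank $N-2\ge4$. The form $q|_{\mathcal K}$ is generically nondegenerate, because $b(\mathcal N,\mathcal N')\ne0$. Its rank on a fibre is at least $4-2$ on $\Delta$ and at least $N-4$ elsewhere, so it is always at least $2$. By Tsen's theorem and Lemma 4.1(a), applied with a larger set $\Delta$, the bundle $\mathcal K$ has a good line.

Let $V_0=H^0(\mathcal K\mathcal L)$, which is the kernel of $(\pi,\pi')$. For $\deg\mathcal L$ large, Proposition 4.2(a) applied to $\mathcal K$ gives $y_0\in V_0$ with $q(y_0)=0$ and $b(y_0,V_0)=W$. Moreover $(\pi,\pi')$ is surjective, so there is $s\in V$ with $\pi(s)\in B^\circ$ and $\pi'(s)\in B'^\circ$.

The scheme
$$\{(t,y)\in\mathbb A^1\times V_0\mid q(ts+y)=0,\ b(ts+y,V_0)=W\}$$
contains $(0,y_0)$ and is smooth over $\mathbb A^1$. So it has a point $(t,y)$ with $t\ne0$. Then $s+t^{-1}y\in X^{\pi,\pi'}$. ∎

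## 5. A local-global principle in two variables

**Theorem 5.1.** *Let $(K,v)$ be complete of rank $1$, with countable value group and $\mathrm{char}(K)\ne2$. Let $F/K$ be a function field in two variables, and let $q$ be a regular quadratic form over $F$ of dimension $N\ge6$. Assume the following.*

(i) *The form $q$ is isotropic over $F^w$ for every rank-$1$ valuation $w$ on $F$ with $\mathcal O_v\subseteq\mathcal O_w$.*

(ii) *Whenever $w$ is a valuation on $F$, trivial on $K$, such that $Fw/K$ has transcendence degree $1$ and $q$ is $w$-unimodular, the residue form of $q$ has Witt index at least $2$.*

*Then $q$ is isotropic over $F$.*

*Proof.* **The quadratic bundle.** Write $q=\langle a_1,\dots,a_N\rangle$. Choose $s\in F$ transcendental over $K$, and let $E$ be the algebraic closure of $K(s)$ in $F$. We may replace $E$ by a finite purely inseparable extension and $F$ by the compositum, by Springer's theorem. So we may assume that $F=E(C)$ for a smooth projective geometrically connected curve $C$ over $E$. Condition (i) persists under this replacement, and so does (ii) for valuations at which all $a_j$ are units. Write $E=K(S)$ as in Section 3.

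Let $\Delta\subseteq C$ be a finite nonempty set containing the zeros and poles of the $a_j$. For $c\in\Delta$, the form $q$ is isotropic over the completion of $F$ at $c$, by (i). In a diagonalisation of the complement of a hyperbolic plane, two entries have values of equal parity. So over this completion
$$q\simeq a\cdot\langle1,-1,b_3,\dots,b_N\rangle,$$
where all $b_j$ are integral and $b_3,b_4$ are units. We use the corresponding lattices at the points of $\Delta$ and the standard lattice elsewhere. This gives $q:\mathcal E\to\mathcal M$ as in Section 4. It has rank at least $4$ on every fibre, and each fibre over $\Delta$ has an isotropic vector outside its radical. By (ii), the fibre $\mathcal E(c)$ has Witt index at least $2$ for every closed point $c\notin\Delta$.

**The cover.** For $x\in S^{\rm an}$, the extension $E_x(C)/F$ is algebraic. By (i) and Theorem 2.1, $q$ is isotropic over $E_x(C)$. It is thus isotropic over $E'(C)$ for a finite separable extension $E'/E$ which consists of meromorphic functions on a neighbourhood of $x$. We obtain a nice cover $(U_i)$ and finite extensions $E_i\subseteq\mathscr M(U_i)$ of $E$ such that $q$ is isotropic over each $E_i(C)$.

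By Lemma 4.1, there are transverse good lines $\mathcal N_i,\mathcal N_i'$ over $E_i$. For each node $\eta\in U_i\cap U_j$, there is also a good line $\mathcal N_\eta$ over $H_\eta$ transverse to $\mathcal N_i$ and $\mathcal N_j$. Fix a line bundle $\mathcal L$ on $C$ whose degree is large enough for Propositions 4.2 and 4.3 to apply to these finitely many lines and pairs. Let $X$ be the resulting scheme over $E$. Let $\pi_i:V\to B_i$ and $\pi_i':V\to B_i'$ be the maps attached to $\mathcal N_i$ and $\mathcal N_i'$, and put $X_i=X^{\pi_i,\pi_i'}$.

Since $E_i/E$ is algebraic, every closed point of $C_{E_i}$ lies over a closed point of $C$. So Proposition 4.2(c) gives:

$(\ast)$ For every $g\in B_i^\circ(E_i)$, the fibre $X\cap\pi_i^{-1}(g)$ is $E_i$-rational.

In particular, the $E_i$-points are Zariski dense in $X^{\pi_i}$.

**Points at the nodes.** Let $\eta\in U_i\cap U_j$ be a node. The lines $\mathcal N_i,\mathcal N_\eta,\mathcal N_j$ define three geometrically irreducible open subsets of $X_{H_\eta}$. By Proposition 4.3, the second meets the first and the third. Hence $X_i\cap X_j$ is a nonempty open subset of $X^{\pi_i}$ over $H_\eta$. By density it contains a point $x_\eta\in X(H_\eta)$.

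**The parametrisations.** Fix $i$. The morphism $(\pi_i,\pi_i'):X_i\to B_i\times B_i'$ is smooth, so it is open on $H_\eta$-points. Choose $g\in B_i(E_i)$ close to $\pi_i(x_\eta)$ for all nodes $\eta\in U_i$ simultaneously. Then there are $y_\eta\in X_i(H_\eta)$ with
$$\pi_i(y_\eta)=g,\qquad\pi_i'(y_\eta)=\pi_i'(x_\eta).$$
In particular $g\in B_i^\circ$. Set
$$\Phi=X_i\cap\pi_i^{-1}(g),\qquad Z_i=\Phi\times_{B_i'}X_i,$$
and let $f_i:Z_i\to X_i$ be the second projection. It is smooth, because $\pi_i':\Phi\to B_i'$ is smooth. It maps $(y_\eta,x_\eta)$ to $x_\eta$.

By $(\ast)$, the variety $\Phi$ is $E_i$-rational. The first projection $Z_i\to\Phi$ is smooth and has a section, namely the diagonal. Its fibres are open subsets of fibres of $X^{\pi_i'}\to B_i'^\circ$, so they are geometrically irreducible. By Proposition 4.2(c), its generic fibre is rational over $E_i(\Phi)$. Hence $Z_i$ is a smooth $E_i$-rational variety.

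We now apply Proposition 3.1 to the open part of $X$ on which $q:V\to W$ is smooth. It yields $z\in V$ with $q(z)=0$ and $b(z,V)=W\ne0$. So $z$ is a nonzero isotropic vector over $F$. ∎

Condition (ii) cannot be omitted, however large the dimension is.

**Example 5.2.** Let $K=\mathbb R(\!(t)\!)$ with its $t$-adic valuation $v$. Let $E=K(x,y)$ with $y^2=x(x-t)(1-x)$, and put $a=1-x$. For $r\ge2$ consider
$$q_1=z_1^2+\dots+z_r^2-z_0^2,\qquad q_2=az^2-z_0^2-z_1^2,$$
and the form $q=q_1+Tq_2$ of dimension $r+2$ over $F=E(T)$.

Let $w$ be a rank-$1$ valuation on a finite extension $E'$ of $E$ with $\mathcal O_v\subseteq\mathcal O_w$. The completion $E'^w$ carries a henselian valuation extending $v$. If $x$ has positive value, then $a$ is a square in $E'^w$. Otherwise $1-t/x$ is a square, and so is $a=y^2x^{-2}(1-t/x)^{-1}$. Thus $q_1$ and $q_2$ have a common zero over $E'^w$, given by $z_0=z_2=1$, $z=a^{-1/2}$ and all other coordinates $0$. This proves (i) for valuations that are nontrivial on $E$.

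This zero lies in the radical of no member of the pencil, and all members have rank at least $3$. By Theorem 2.1, the regular part of the member at any closed point of $\mathbb P^1_E$ is isotropic over the residue field of that point. This proves (i) for valuations that are trivial on $E$.

Suppose that $q$ is isotropic. By the Amer–Brumer theorem [EKM08, §17], $q_1$ and $q_2$ have a common nontrivial zero over $E$. Since $E$ is real, we may normalise it so that $z_0=1$. Work over a real closure of $K$ in which $t>0$. On the oval $t\le x\le1$ the $z_j$ have no poles, so $az^2=1+z_1^2$ has neither zeros nor poles there. The function $a$ has a double zero at $(1,0)$ and no other zero or pole on the oval. So $z$ changes sign exactly once along the oval, which is impossible. Hence $q$ is anisotropic.

## 6. Function fields in two variables over a henselian valued field

**Proposition 6.1.** *Let $(K,v)$ and $F$ be as in Theorem 5.1. Let $U\ge2u_1(K)$ be an integer such that $u(F^w)\le U$ for every rank-$1$ valuation $w$ on $F$ extending $v$. Then $u(F)\le U$.*

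*Proof.* We have $U\ge4$. By (F4), it suffices to show that every regular torsion form $q$ over $F$ of dimension $N>\max\{U,5\}$ is isotropic. We check the hypotheses of Theorem 5.1.

(i) Up to equivalence, $w$ either extends $v$ or is trivial on $K$. In the first case $u(F^w)\le U$ by assumption. In the second case let $r=\mathrm{rrk}(wF)\in\{1,2\}$. By Abhyankar's inequality [EP05, Theorem 3.4.3], $Fw/K$ has transcendence degree at most $2-r$. So (F1), (F3) and Lemma 2.2(a) give
$$u(F^w)\le2^ru_{2-r}(K)\le2u_1(K)\le U.$$
In both cases $q$ is isotropic over $F^w$.

(ii) The residue form is torsion by (F1). Its anisotropic part therefore has dimension at most $u_1(K)<N/2$. So its Witt index exceeds $N/4$, and hence is at least $2$. ∎

**Theorem 6.2.** *Let $(K,v)$ be henselian with $\mathrm{char}(Kv)\ne2$. Then $u_2(K)=[vK:2vK]\,u_2(Kv)$. If $u(E)=u$ for all function fields in two variables $E/Kv$, then $u(F)=[vK:2vK]\,u$ for all function fields in two variables $F/K$.*

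*Proof.* Set $m=[vK:2vK]$ and $U=m\,u_2(Kv)$. By Lemma 2.2(c) we have $u_2(K)\ge U$. To prove the converse we may assume that $U$ is finite.

Suppose first that $v$ has rank $1$ and $vK$ is countable. Passing to the perfect closure changes neither $m$, nor $u_2(K)$, nor $u_2(Kv)$, by Lemma 2.2(b). By Lemma 2.2(e) we may then assume that $K$ is complete. Formula (1) gives $2u_1(K)=2m\,u_1(Kv)\le U$.

Let $F/K$ be a function field in two variables, and let $w$ be a rank-$1$ extension of $v$ to $F$. Let $r=\mathrm{rrk}(wF/vK)$. Then $Fw/Kv$ has transcendence degree at most $2-r$, and so
$$u(F^w)=[wF:2wF]\,u(Fw)\le2^rm\,u_{2-r}(Kv)\le U.$$
Proposition 6.1 yields $u(F)\le U$.

Suppose next that $vK$ has finite rational rank. Then it is countable and of finite rank, and we use induction on the rank. The case of rank $0$ is trivial. Otherwise let $v'$ be the coarsening of $v$ of rank $1$, and let $\bar v$ be the valuation induced on $Kv'$. Both are henselian, with residue characteristic different from $2$. If $\Gamma$ denotes the value group of $\bar v$, then
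$$u_2(K)=[v'K:2v'K]\,u_2(Kv')=[v'K:2v'K]\,[\Gamma:2\Gamma]\,u_2(Kv)=U.$$

In general, let $q$ be an anisotropic torsion form over a function field in two variables $F/K$. There are a finitely generated subfield $K_0\subseteq K$ and a function field in two variables $F_0/K_0$ inside $F$ such that $q$ is defined and torsion over $F_0$. By [BDM, Lemma 2.3], there is a field $K_1$ with $K_0\subseteq K_1\subseteq K$ such that:

- $v|_{K_1}$ is henselian;
- $vK_1/vK_0$ is torsion;
- $vK/vK_1$ has no element of order $2$;
- $Kv/K_1v$ is purely inseparable.

Then $vK_1$ has finite rational rank, $[vK_1:2vK_1]\le m$ and $u_2(K_1v)=u_2(Kv)$. Since $q$ is anisotropic and torsion over $K_1F_0$, the previous case gives $\dim q\le u_2(K_1)\le U$.

For the last statement, choose $w$ on $F$ as in Lemma 2.2(d), so that $u(Fw)=u$. We may assume that $u$ is finite, since otherwise [BDM, Prop. 4.4] gives $u(F)=\infty$. If $F$ is real, then so are $K$, $Kv$ and $Kv(X,Y)$, and hence $u$ is even. In every case (F2) gives $u(F)\ge mu$, and the first part gives equality. ∎

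**Corollary 6.3.** *Let $R$ be any real closed field. Every function field in two variables over $R$ has $u$-invariant $4$.*

*Proof.* The convex hull of $\mathbb Z$ in $R$ is a henselian valuation ring with divisible value group and archimedean real closed residue field $R_0$. By Benoist's theorem and the Tarski–Seidenberg principle, $u_2(R_0)\le4$ [Ben19, Introduction]. So $u_2(R)\le4$ by Theorem 6.2. The lower bound follows from [BDM, Prop. 5.4], applied over a subfield $R(s)$. ∎

**Example 6.4.** For any field $k$ with $\mathrm{char}(k)\ne2$, we have $u_2(k(\!(t)\!))=2u_2(k)$. If $K$ is the field of Hahn series over $k$ with value group $\Gamma$, then $u_2(K)=[\Gamma:2\Gamma]\,u_2(k)$. For $R$ real closed, every function field in two variables over $R(\!(t_1)\!)\cdots(\!(t_m)\!)$ has $u$-invariant $2^{m+2}$.

**Question 6.5.** Does Theorem 6.2 hold with $u_n$ in place of $u_2$ for all $n\geq3$?

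Our proof uses that the divisor $D$ in Proposition 4.2 has dimension $0$. For $n\ge3$ one would need isotropic vectors of a prescribed degree along $D$, and a bound on the $u$-invariant gives no control on degrees.

## 7. Dyadic valuations

We write rank-$1$ valuations as absolute values. Let $K$ be a rank-$1$ valued field with $0<|2|<1$, and let $\delta\in\mathbb N$. We say that $K$ has *property $(S_\delta)$* if there are $t_1,\dots,t_\delta\in K$ such that for every $a\in K$ there are $y_1,\dots,y_\delta\in K$ with
$$\max_I|t_Iy_I^2|\le|a|\qquad\text{and}\qquad\Big|a-\sum_It_Iy_I^2\Big|\le|2a|.$$
This property passes to the completion.

**Lemma 7.1.** *Let $(K,v)$ be henselian and defectless of rank $1$, with $0<|2|<1$. If $\delta=[vK:2vK]\,[Kv:Kv^{(2)}]$ is finite, then $K$ has property $(S_\delta)$.*

*Proof.* Choose elements of $K$ whose values form a basis of $vK/2vK$, and units whose residues form a $2$-basis of $Kv$. Let $t_1,\dots,t_\delta$ be the products of the subsets of these elements. The field $K_1$ generated over $K$ by the $\sqrt{t_I}$ has degree $\delta$, value group $\frac12vK$ and residue field $(Kv)^{1/2}$, and the $\sqrt{t_I}$ form an orthogonal basis of $K_1/K$. For every $r\in K^\times$ there is $\beta'\in K_1$ with $|r-\beta'^2|<|r|$.

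Let $a\in K^\times$. The extension $K_1(\sqrt a)/K_1$ is defectless. So there is $\beta=\sum y_I\sqrt{t_I}\in K_1$ for which $\gamma=\sqrt a-\beta$ has minimal absolute value. Then $|\beta|^2\le|a|$, and hence $|t_Iy_I^2|\le|a|$ for all $I$. Put $r=a-\sum t_Iy_I^2$. Expanding the square gives $|\gamma^2-r|\le|2a|$.

Suppose that $|r|>|2a|$. Then $|\gamma|^2=|r|$. With $\beta'$ as above, each term on the right of
$$(\gamma-\beta')^2=(\gamma^2-r)+(r-\beta'^2)+2\beta'(\beta'-\gamma)$$
has absolute value less than $|r|$. This contradicts the minimality of $|\gamma|$. ∎

The next proof combines Tsen's counting argument with the proof of the inequality $u(k)\le2[k:k^{(2)}]$ in characteristic $2$ (see [MMW91]).

**Proposition 7.2.** *Let $K$ be complete with property $(S_\delta)$. Let $L/K$ be an extension of rank-$1$ valued fields of transcendence degree at most $n$, and let $\widehat L$ be the completion of $L$. Then $u(\widehat L)\le2^{n+1}\delta$.*

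*Proof.* Fix $\theta<1$ with $\theta^5>|2|$. Vectors $e_r$ in a normed space are *$\theta$-orthogonal* if $\|\sum\xi_re_r\|\ge\theta\max\|\xi_re_r\|$ for all scalars $\xi_r$. Over a complete field, a normed space of finite dimension has a $\theta$-orthogonal basis, and every subspace is the image of projections of norm arbitrarily close to $1$ [BGR84, Section 2.6].

Let $M=2^n\delta$, and suppose that $q$ is anisotropic of dimension $2M+1$ over $\widehat L$. By Hensel's Lemma, $|b(x,y)|^2\le|q(x)q(y)|$ for all $x,y$. So $|q|^{1/2}$ is a norm.

We choose nonzero vectors $x_0,\dots,x_M$ successively. The vector $x_j$ is taken orthogonal for $b$ to $x_0,\dots,x_{j-1}$, and in the kernel of a projection onto their span of norm at most $\theta^{-1/M}$. These are at most $2j\le2M$ linear conditions, so the choice is possible. The resulting vectors are $\theta$-orthogonal. Hence the elements $a_j=q(x_j)$ satisfy
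$$\Big|\sum_ja_j\xi_j^2\Big|\ge\theta^2\max_j|a_j\xi_j^2|\qquad\text{for all }\xi_0,\dots,\xi_M\in\widehat L.\tag{2}$$
This inequality survives a small change of the $a_j$, so we may assume that $a_j\in L$.

Let $A_m\subseteq L$ be the $K$-span of the monomials of degree at most $m$ in the $a_j$. For large $m$, its dimension is a polynomial in $m$ of degree at most $n$. So we can fix $m$ with
$$(M+1)\dim A_m>\delta\dim A_{2m+1}.$$
Take $\theta$-orthogonal $K$-bases $(e_r)$ of $A_m$ and $(f_s)$ of $A_{2m+1}$. Write $a_je_r^2=\sum_sc_{jrs}f_s$, so that $|c_{jrs}f_s|\le\theta^{-1}|a_je_r^2|$. Let $y_{jrsI}$ be the elements that $(S_\delta)$ provides for $c_{jrs}$.

By the choice of $m$, the linear system
$$\sum_{j,r}y_{jrsI}\,\xi_{jr}=0\qquad\text{for all }s,I$$
has a nontrivial solution $(\xi_{jr})$ over $K$. Put $\xi_j=\sum_r\xi_{jr}e_r$ and $\mu=\max|a_j\xi_{jr}^2e_r^2|>0$. Then $\max_j|a_j\xi_j^2|\ge\theta^2\mu$. On the other hand, modulo elements of absolute value at most $|2|\theta^{-1}\mu$,
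$$\sum_ja_j\xi_j^2\equiv\sum_{j,r,s}\xi_{jr}^2c_{jrs}f_s\equiv\sum_{s,I}t_If_s\sum_{j,r}(y_{jrsI}\xi_{jr})^2\equiv\sum_{s,I}t_If_s\Big(\sum_{j,r}y_{jrsI}\xi_{jr}\Big)^2=0.$$
Together with (2), this gives $\theta^4\mu\le|2|\theta^{-1}\mu$, a contradiction. ∎

**Theorem 7.3.** *Let $(K,v)$ be henselian and defectless, with $\mathrm{char}(K)=0$ and $\mathrm{char}(Kv)=2$. Set $\delta=[vK:2vK]\,[Kv:Kv^{(2)}]$. Then $2^n\delta\le u_n(K)\le2^{n+1}\delta$ for $n\in\{1,2\}$.*

*Proof.* A field $k$ of characteristic $2$ has anisotropic diagonal forms of every finite dimension up to $[k:k^{(2)}]$. So $u_n(Kv)\ge2^n[Kv:Kv^{(2)}]$, and Lemma 2.2(c) gives the lower bound. For the upper bound we may assume that $\delta$ is finite.

Suppose first that $K$ is complete of rank $1$, with countable value group and property $(S_\delta)$. Let $F/K$ be a function field in one variable, and let $w$ be a valuation on $F$ as in Theorem 2.1. If $w$ extends $v$, then $u(F^w)\le4\delta$ by Proposition 7.2. If $w$ is trivial on $K$, then $w$ is discrete and $Fw/K$ is finite. In that case $u(F^w)=2u(Fw)\le4\delta$, by (F1) and Proposition 7.2. Theorem 2.1 now gives $u_1(K)\le4\delta$. Propositions 6.1 and 7.2, with $U=8\delta$, then give $u_2(K)\le8\delta$.

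Next let $(K,v)$ be as in the statement and of rank $1$. It has property $(S_\delta)$ by Lemma 7.1. An anisotropic form over a function field over $K$ is defined over a function field over some countable subfield $K_0$. By a countable sequence of enlargements, we may assume that $K_0$ is relatively algebraically closed in $K$ and has property $(S_\delta)$. Then $K_0$ is henselian. By Lemma 2.2(e), the bound follows from the first case applied to the completion of $K_0$.

In general, $v$ is the composite of three henselian valuations:

- a valuation $v_0$ on $K$ with residue characteristic $0$;
- a rank-$1$ valuation $v_1$ on $K_1=Kv_0$ whose residue field $k$ has characteristic $2$;
- a valuation $v_2$ on $k$ with residue field $Kv$.

All three are defectless. Indeed, ramification indices multiply under composition, and finite extensions of a residue field lift to extensions of the same degree, so a defect in one of them would give a defect for $v$. Applying this to the finite subextensions of $k^{1/2}/k$ gives
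$$[k:k^{(2)}]\le[v_2k:2v_2k]\,[Kv:Kv^{(2)}].$$
By (1) or Theorem 6.2 for $v_0$, and the rank-$1$ case for $v_1$, we conclude that
$$u_n(K)=[v_0K:2v_0K]\,u_n(K_1)\le2^{n+1}[v_0K:2v_0K]\,[v_1K_1:2v_1K_1]\,[k:k^{(2)}]\le2^{n+1}\delta.\qquad∎$$

**Corollary 7.4.** *In the situation of Theorem 7.3, assume that $Kv$ is perfect and has a finite extension of even degree. Then $u(F)=8\,[vK:2vK]$ for every function field in two variables $F/K$.*

*Proof.* The upper bound is Theorem 7.3. Choose $w$ as in Lemma 2.2(d). The field $Fw$ has a discrete valuation whose residue field is a function field in one variable over $Kv$. That residue field has $u$-invariant at least $4$, by [BDM, Prop. 5.4]. Applying (F2) twice gives the lower bound. ∎

Henselian discretely valued fields of characteristic $0$ are defectless. So for a dyadic such field $K$, Theorem 7.3 gives $u_2(K)\le16\,[Kv:Kv^{(2)}]$. Under the hypotheses of Corollary 7.4, every function field in two variables over $K$ then has $u$-invariant $16$. For finite extensions of $\mathbb Q_2$ this value is due to Leep [Lee13].
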